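\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\newcommand{\dbar}{\bar d}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}

\title{Continuous fields of Bernoulli shifts and their entropy\\
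Ornstein isomorphisms with parameters and contractible centralizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-1.5em}
\begin{abstract}
Let $\Gamma$ be a countably infinite amenable group and $P$ a metrizable
space. Two $\dbar$-continuous families of Bernoulli processes over $P$
with the same entropy function are related by a continuous family of
isomorphisms. This family can be prescribed on a closed subset of $P$.
Every continuous family of joinings can be approximated by such families.
The same statements hold for Sinai's factor maps. Consequently Bernoulli
fields over $P$ are classified by the lower semicontinuous functions
$P\to(0,\infty]$, with no restriction on the dimension of $P$.

The measure-theoretic centralizer of every nontrivial Bernoulli shift
over $\Gamma$ is homeomorphic to Hilbert space. For $\Gamma=\Z$, its
quotient by its center has the homotopy type of a circle. On a closed
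connected manifold, measurable conjugacies between volume-preserving
$C^2$ Anosov diffeomorphisms of equal entropy can be chosen continuously
and compatibly with composition. An example over a convergent sequence
shows that weak continuity of the families is not sufficient.
\end{abstract}
\setcounter{tocdepth}{1}
{\small\tableofcontents}
\clearpage

\section{Introduction}\label{sec:intro}

Entropy classifies Bernoulli shifts up to measurable isomorphism
\cite{Orn}. It also decides which Bernoulli shifts are factors of a given
ergodic system \cite{Sinai}. Ornstein and Weiss extended both theorems to
free actions of countably infinite amenable groups \cite{OW87}. The
systems to which these results apply usually depend on parameters, such
as a probability vector, a potential, or a diffeomorphism. The theorems
then give an isomorphism for each value of the parameter separately.

The problem considered here is whether entropy remains a complete
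invariant for families. Suppose that two continuous families of Bernoulli
processes have equal entropies at every parameter. Can the isomorphisms
be chosen continuously? For a locally trivial family the answer is
governed by the homotopy type of the centralizer of the fiber, so the
problem includes the determination of that homotopy type. When the
entropy varies, nearby fibers are not isomorphic, and even local
existence needs a proof.

For other systems, families do carry new invariants. Rotate
$S^3\subset\mathbb C^2$ by a fixed irrational angle. The Haar measures on
the Hopf circles form a family of isomorphic ergodic systems over $S^2$,
and a continuous choice of isomorphisms would be a section of the Hopf
fibration (Example~\ref{ex:hopf}). Spheres occur among Bernoulli shifts
just as naturally. For $q\geq3$ and $\log(q-1)<h<\log q$, the probability
vectors of length $q$ and entropy $h$ form a sphere $S^{q-2}$. Ornstein's
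method relates two nearby vectors by an isomorphism which changes few
symbols. Composing such isomorphisms around a loop gives an automorphism,
and that method gives no control over it.

We fix a countably infinite amenable group $\Gamma$. A family of factor
maps is called continuous if its graph joinings depend continuously on
the parameter. For a fixed source this is continuity in measure. A
\emph{Bernoulli field} is a family of systems which is locally
isomorphic, in this sense, to a family of Bernoulli processes that is
continuous in Ornstein's metric $\dbar$. For a finite alphabet,
$\dbar$-continuity of such a family means that the cylinder probabilities
and the entropy are continuous. We allow a Cantor alphabet, so that
infinite entropy is included.

\paragraph{Main results.}
The first result is an approximation theorem. Let $(\mu_t)$ and $(\nu_t)$
be $\dbar$-continuous families of Bernoulli processes over a metrizable
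space $P$, with $h(\mu_t)=h(\nu_t)$. Every continuous family of joinings
of $\mu_t$ and $\nu_t$ can be approximated by a continuous family of
isomorphisms. It need not be changed on a closed set over which it
already consists of isomorphisms. Theorem~\ref{thm:main} gives this
together with the corresponding statement for factor maps out of free
ergodic processes.

The second result is the classification. For every metrizable $P$,
entropy gives a bijection
\[
 \{\text{Bernoulli fields over }P\}/{\cong}
 \ \longrightarrow\
 \{\text{lower semicontinuous functions }P\to(0,\infty]\}.
\]
Any two isomorphisms between the same fields are homotopic
(Theorem~\ref{thm:classification}).

The third result identifies the group of symmetries of one fiber. For a
Bernoulli process $\mu$ of finite or infinite entropy, the group $C(\mu)$
of measure-preserving transformations commuting with $\Gamma$ is
homeomorphic to $\ell^2$ (Theorem~\ref{thm:centralizer}). In particular
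it is contractible.

As an application, let $f,g$ range over the $C^2$ Anosov diffeomorphisms
of a closed connected manifold which preserve a given volume. For all
pairs of equal entropy, Corollary~\ref{cor:anosov} gives
measure-preserving transformations $\Psi_{g,f}$, continuous in $(g,f)$,
with
\[
 \Psi_{g,f}\,f=g\,\Psi_{g,f},\qquad
 \Psi_{f,f}=\id,\qquad
 \Psi_{g',g}\Psi_{g,f}=\Psi_{g',f}.
\]

\paragraph{Proof strategy.}
Joinings form a convex set, so local choices of joinings can be glued by
a partition of unity. A proper convex combination of distinct graphs is
never a graph. We replace it by time sharing: a slowly varying function
of the source decides which of several codes to apply. This function is
built from clopen Rokhlin castles which work for all free invariant
measures at once. Its scale varies continuously with the parameter, and
for this reason the dimension of $P$ plays no role.

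The output of the shared code must also retain enough entropy. A lower
bound on entropy is not a weakly open condition. A lower bound on the
mutual information between output and source is both open and convex.
Time sharing therefore preserves it without further estimates. Random
block codes show that the bound can be met near every joining. Since the
target is finitely determined, the output can then be corrected to have
the exact law. Michael's selection theorem makes the correction
continuous, and iteration gives the theorem.

\paragraph{Relation to earlier work.}
Burton and Rothstein proved the theorems of Sinai and Ornstein by showing
that the required maps are residual among ergodic joinings \cite{BR}; see
also Burton, Keane and Serafin \cite{BKS}. For $\Gamma=\Z$ and a
one-point parameter space, Theorem~\ref{thm:main} is essentially their
density statement. Our last step is their Baire category argument,
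applied to sections. Ornstein and Weiss used isomorphisms close to the
identity to compare a hyperbolic system with one small perturbation
\cite{OW91}. Corollary~\ref{cor:anosov} makes such comparisons
simultaneously and continuously. Rudolph showed that the center of the
centralizer of a Bernoulli $\Z$-shift consists of the powers of the shift
\cite{Rudolph}. We know of no earlier determination of the homotopy type
of this centralizer.

The full automorphism group of an atomless probability space is
contractible by Keane \cite{Keane} and is homeomorphic to $\ell^2$ by Nhu
\cite{Nhu}. Similar results hold for full groups \cite{KT} and for the
isometry group of the Urysohn space \cite{Melleray}. We follow these
papers in passing from the absolute retract property to Hilbert space
through \cite{DT}. The language of fields comes from Dixmier and Douady
\cite{DD}. For operator algebras, contractibility of automorphism groups
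and its relation to bundles and continuous selections are developed in
\cite{PT,DP,Ozawa}. Those contractions use absorption of a tensor factor.
A Bernoulli shift of finite entropy absorbs no nontrivial Bernoulli
factor.

\paragraph{Scope and organization.}
All isomorphisms in this paper are measurable and are taken modulo null
sets. We make no claim that they are finitary. Flows and nonamenable
groups are not treated.

Section~\ref{sec:prelim} defines processes and fields.
Section~\ref{sec:theorems} states the theorems and lists the external
results on which they rest. Sections~\ref{sec:castle}
and~\ref{sec:sharing} construct continuous families of codes, without any
use of entropy. Section~\ref{sec:entropy} contains the entropy estimate,
in which no parameter occurs. Section~\ref{sec:proof} combines them.
Section~\ref{sec:classification} proves the classification and determines
the centralizer. Section~\ref{sec:examples} treats Anosov diffeomorphisms
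and two examples.

\section{Preliminaries: processes, joinings, and fields}\label{sec:prelim}

For a compact metrizable $\Gamma$-space $Z$, let $M(Z)$ be the space of
invariant Borel probability measures with the weak$^*$ topology. A measure
is \emph{free} if almost every point has trivial stabilizer. A free
measure has no atoms, since $\Gamma$ is infinite.

\subsection{Processes and codes}

Put $A=\{0,1\}^{\N}$, where $\N=\{1,2,\ldots\}$. Give $A$ the metric
$\rho(a,a')=2^{-r}$, where $r$ is the first digit at which $a$ and $a'$
differ. A finite alphabet is embedded in $A$ by words of a fixed length
followed by zeros. The group acts on $\Omega=A^\Gamma$ by
$(gx)_s=x_{sg}$. We write $x^k$ for the configuration obtained by keeping
the first $k$ digits at every site, and $x^k_F$ for its restriction to
$F\subseteq\Gamma$.

A \emph{process} is an element of $M(\Omega)$. It is \emph{Bernoulli} if
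it is isomorphic to a Bernoulli shift with a nontrivial base. It is a
\emph{B-process} if it is a factor of a Bernoulli shift. A B-process is
ergodic. A Bernoulli process is a free B-process of positive entropy.

Points of $\Omega\times\Omega$ are written $(x,y)$. For processes
$\mu,\nu$, let $E(\nu)\subset M(\Omega\times\Omega)$ consist of the
measures with second marginal $\nu$. Let $J(\mu,\nu)\subset E(\nu)$
consist of those with first marginal $\mu$. Both sets are nonempty,
compact and convex. Ornstein's metric is
\[
 \dbar(\mu,\nu)=\min_{\lambda\in J(\mu,\nu)}\int\rho(x_e,y_e)\,d\lambda .
\]

A \emph{code} is a Borel map $c:\Omega\to A$. It defines the equivariant
map $\hat c(y)_g=c(gy)$. Let $\gamma(c,\nu)\in E(\nu)$ be the law of
$(\hat c(y),y)$. If $c$ is continuous, then $\gamma(c,\nu)$ is continuous
in $\nu$. For $\lambda\in E(\nu)$ put
\[
 \Delta(c,\lambda)=\int\rho(x_e,c(y))\,d\lambda .
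\]
A joining of $\mu$ with $\hat c_*\nu$ lifts to a joining of $\mu$ with
$\nu$, by the relatively independent construction over $\hat c_*\nu$.
Hence
\begin{equation}\label{eq:lift}
 \min_{\lambda\in J(\mu,\nu)}\Delta(c,\lambda)=\dbar(\mu,\hat c_*\nu).
\end{equation}

Enumerate the clopen sets of $\Omega\times\Omega$ as $B_1,B_2,\ldots$.
Choose $k_i$ and a nonempty finite set $F_i$ such that $B_i$ depends only
on $(x^{k_i}_{F_i},y^{k_i}_{F_i})$. Let $B_i^*$ be the image of $B_i$
under the exchange of $x$ and $y$. We metrize $M(\Omega\times\Omega)$ by
\[
 d(\lambda,\lambda')=\sum_i\frac{2^{-i-k_i-1}}{|F_i|}
 \bigl(|\lambda(B_i)-\lambda'(B_i)|+|\lambda(B_i^*)-\lambda'(B_i^*)|\bigr).
\]
This metric comes from an affine embedding into $\ell^1$ and is invariant
under the exchange. Under $\lambda$, the patterns $x^k_F$ and
$\hat c(y)^k_F$ differ with probability at most
$2^k|F|\Delta(c,\lambda)$. Therefore
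\begin{equation}\label{eq:metric}
 d\bigl(\lambda,\gamma(c,\nu)\bigr)\leq\Delta(c,\lambda)
 \qquad(\lambda\in E(\nu)).
\end{equation}

\subsection{Fields and their morphisms}

Parameter spaces are always metrizable. A \emph{field} over $P$ is a
compact metrizable $\Gamma$-space $Z$ with a continuous map
$t\mapsto\zeta_t\in M(Z)$. Given another field $(Z',\zeta'_t)$, a family
of factor maps $\varphi_t:(Z,\zeta_t)\to(Z',\zeta'_t)$ is
\emph{continuous} if the law of $(\varphi_t(z),z)$ is continuous in $t$.
An \emph{isomorphism of fields} is a continuous family of isomorphisms.
Its inverse is continuous by the symmetry of the definition.

\begin{lemma}\label{lem:continuity}
A family $(\varphi_t)$ is continuous if and only if, for every $t_0\in P$,
$f\in C(Z')$ and $\varepsilon>0$, there is $u\in C(Z)$ with
$\|f\circ\varphi_t-u\|_{L^1(\zeta_t)}<\varepsilon$ for all $t$ near $t_0$.
Composites of continuous families are continuous. If $\zeta_t$ is
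constant, continuity means continuity in measure.
\end{lemma}
\begin{proof}
For a continuous family, choose $u$ at $t_0$ and integrate the continuous
function $|f(z')-u(z)|$ against the graph joinings. Conversely, for
$v\in C(Z)$ the integral $\int(f\circ\varphi_t)v\,d\zeta_t$ is within
$\varepsilon\|v\|_\infty$ of the continuous function
$t\mapsto\int uv\,d\zeta_t$ near $t_0$. Products $f(z')v(z)$ span a dense
subspace of $C(Z'\times Z)$. The last two assertions follow from the
criterion and the triangle inequality.
\end{proof}

Write $h_k(\mu)$ for the entropy of the finite-valued process $x^k$ under
$\mu$. The entropy of $\mu$ is $h(\mu)=\sup_kh_k(\mu)$.

\begin{definition}\label{def:field}
A family of processes $(\mu_t)_{t\in P}$ is \emph{regular} if it is
weak$^*$ continuous and each function $t\mapsto h_k(\mu_t)$ is continuous.
A \emph{Bernoulli field} is a field which is isomorphic, over a
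neighborhood of each point of $P$, to a regular family of Bernoulli
processes.
\end{definition}

A $\dbar$-continuous family is regular by Fano's inequality. For
B-processes the converse follows from \ref{ext:FD} below. Thus
Definition~\ref{def:field} agrees with the description in the
introduction.

\section{Conventions and the theorems}\label{sec:theorems}

A \emph{section} of a family of sets $G_t\subset M(\Omega\times\Omega)$
is a continuous map $t\mapsto\lambda_t\in G_t$.

\begin{theorem}[Approximation and extension]\label{thm:main}
Let $(\mu_t)$ and $(\nu_t)$ be regular families over a metrizable space
$P$, and put $J_t=J(\mu_t,\nu_t)$. Assume one of the following.
\begin{itemize}[leftmargin=2.5em]
\item[\textup{(S)}] Each $\mu_t$ is a B-process, each $\nu_t$ is free and
ergodic, and $h(\mu_t)\leq h(\nu_t)$. Let $G_t\subset J_t$ be the set of
graphs of factor maps from $\nu_t$ to $\mu_t$.
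\item[\textup{(O)}] Each $\mu_t$ and each $\nu_t$ is Bernoulli, and
$h(\mu_t)=h(\nu_t)$. Let $G_t\subset J_t$ be the set of graphs of
isomorphisms.
\end{itemize}
Let $P_0\subseteq P$ be closed, possibly empty.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
\item Let $\lambda$ be a section of $J$ with $\lambda_t\in G_t$ on $P_0$,
and let $\varepsilon:P\to(0,\infty)$ be continuous. There is a section
$\lambda'$ of $G$ which equals $\lambda$ on $P_0$ and satisfies
$d(\lambda'_t,\lambda_t)<\varepsilon(t)$ everywhere.
\item Every section of $G$ over $P_0$ extends to a section of $G$ over $P$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Classification of Bernoulli fields]\label{thm:classification}
For every metrizable space $P$, the entropy function gives a bijection
from the isomorphism classes of Bernoulli fields over $P$ to the lower
semicontinuous functions $P\to(0,\infty]$. If two Bernoulli fields have
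the same entropy function, every isomorphism between them over a closed
subset extends over $P$. Any two extensions are homotopic relative to
that subset.
\end{theorem}

The centralizer $C(\mu)$ is a Polish group under convergence in measure.
By Lemma~\ref{lem:continuity}, passing to graphs embeds it in
$J(\mu,\mu)$.

\begin{theorem}[The centralizer]\label{thm:centralizer}
For every Bernoulli process $\mu$, the group $C(\mu)$ is homeomorphic to
$\ell^2$. There is a homotopy $H:J(\mu,\mu)\times[0,1]\to J(\mu,\mu)$ with
$H_0=\id$ such that $H_s$ takes values in $C(\mu)$ for all $s>0$.
\end{theorem}

For finite $K,T\subset\Gamma$ put
$\partial_KT=\{g\in T:Kg\not\subseteq T\}$. A nonempty finite set $T$ is
\emph{$(K,\eta)$-invariant} if $|\partial_KT|<\eta|T|$. The proof of
Theorem~\ref{thm:main} uses the mean ergodic theorem and the following
external results.

\begin{enumerate}[label=\textup{(E\arabic*)},leftmargin=3em]
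\item\label{ext:entropy}
For jointly stationary finite-valued processes $\xi,\xi'$,
\[
 h(\xi\mid\xi'):=h(\xi,\xi')-h(\xi')
 =\inf_{F,F'}\frac{H(\xi_F\mid\xi'_{F'})}{|F|},
\]
where $F,F'$ range over nonempty finite sets. This combines the
Abramov--Rokhlin formula \cite{WZ} with the infimum rule \cite{DFR}.
Entropy is affine in the law. Thus conditional entropy is affine and
upper semicontinuous in the joint law.

\item\label{ext:SMB}
For an ergodic process $\mu$, the functions $-|S|^{-1}\log\mu[x^k_S]$
converge to $h_k(\mu)$ in $L^1(\mu)$ as $S$ becomes more invariant
\cite{Kieffer}. Here $[x^k_S]$ is the cylinder of the indicated pattern.

\item\label{ext:tiling}
For every $K$ and $\eta>0$, there is a partition of $\Gamma$ into right
translates of finitely many $(K,\eta)$-invariant shapes whose orbit
closure has topological entropy zero \cite{DHZ}.

\item\label{ext:FD}
Finite-valued factors of Bernoulli shifts are finitely determined
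\cite[Part~III]{OW87}. We use this in the following form. For every
B-process $\mu$ and $\varepsilon>0$, there are $k$, $\delta>0$ and a
convex open neighborhood $N$ of $\mu$ such that every ergodic
$\mu'\in N$ with $h_k(\mu')>h_k(\mu)-2\delta$ satisfies
$\dbar(\mu,\mu')<\varepsilon$. To obtain this form, choose
$2^{-k}<\varepsilon/2$, apply the cited result to $x^k$, and lift the
resulting joining.

\item\label{ext:Michael}
A lower semicontinuous family of nonempty closed convex subsets of a
Banach space over a metrizable space has a continuous selection. The
selection may be prescribed continuously on any closed subset
\cite{Michael}.
\end{enumerate}

If the sum of two real upper semicontinuous functions is continuous, both
are continuous. By \ref{ext:entropy}, it follows that in a weakly
continuous family over a finite alphabet, continuity of the entropy
passes to every one-site factor. Such a family is therefore regular as
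soon as its entropy is continuous.

\section{One castle for all free measures}\label{sec:castle}

The following construction is a clopen form of the exhaustion argument of
Ornstein--Weiss and Connes--Feldman--Weiss \cite{OW87,CFW}. It does not
refer to a measure.

\begin{lemma}[Universal castle]\label{lem:castle}
Let $K\subset\Gamma$ be finite and $\varepsilon>0$. There are clopen sets
$C_j\subset\Omega$ and finite sets $T_j\subset\Gamma$, $j\in\N$, such that
the levels $gC_j$, $g\in T_j$, are pairwise disjoint and every free
process $\nu$ satisfies
\[
 \sum_j|T_j|\,\nu(C_j)=1,\qquad
 \sup_j|T_j|\,\nu(C_j)\leq\varepsilon,\qquad
 \sum_j|\partial_KT_j|\,\nu(C_j)\leq\varepsilon .
\]
\end{lemma}
\begin{proof}
We may assume that $K$ is symmetric and contains $e$. Put
$\eta=\varepsilon/|K|$. Choose a $(K,\eta)$-invariant set $F$ and a finite
set $L\supseteq F$ with $|F|\leq\varepsilon|L|$. List the clopen sets $D$
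whose translates $gD$, $g\in L$, are pairwise disjoint as
$D_1,D_2,\ldots$, with each set repeated infinitely often. Every point
with trivial stabilizer lies in one of them.

Start with $R_0=\Omega$. At stage $n$ put
\[
 F_n(y)=\{g\in F:gy\in R_{n-1}\},
\]
and accept $y\in D_n$ if $|F_n(y)\cap\partial_KF|<\eta|F_n(y)|$. Divide
the accepted set according to the value of $F_n(y)$. This gives finitely
many clopen bases, whose shapes are these values. Their levels are
disjoint and lie in $R_{n-1}$. Remove them to obtain the clopen set
$R_n$. Let $(C_j,T_j)$ enumerate the towers of all stages, adding empty
bases if necessary. Each base has measure at most $1/|L|$, which gives
the second assertion.

Put $R=\bigcap_nR_n$ and $F_\infty(y)=\{g\in F:gy\in R\}$. If $\nu(R)>0$,
then
\[
 \int|F_\infty(y)\cap\partial_KF|\,d\nu=|\partial_KF|\,\nu(R)
 <\eta|F|\,\nu(R)=\eta\int|F_\infty(y)|\,d\nu .
\]
Hence some $y$ with trivial stabilizer satisfies
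$|F_\infty(y)\cap\partial_KF|<\eta|F_\infty(y)|$. In particular
$F_\infty(y)$ is nonempty. For large $n$ we have $F_n(y)=F_\infty(y)$, and
for one such $n$ we have $y\in D_n$. At that stage the points $gy$,
$g\in F_\infty(y)$, are removed, although they belong to $R$. This
contradiction proves the first assertion.

Let $B$ be the union of the levels $gC_j$ with $g\in T_j\cap\partial_KF$.
The acceptance rule gives $\nu(B)\leq\eta$. Suppose that $z=gy$, where
$y\in C_j$ was accepted at stage $n$ and $g\in T_j$, and that
$sg\notin T_j$ for some $s\in K$. If $sg\notin F$, then $z\in B$.
Otherwise $sz$ was removed at an earlier stage, say as $sz=g'y'$ with
$y'$ in a base and $g'$ in its shape. The point $z=s^{-1}g'y'$ survived
that stage. Hence $s^{-1}g'\notin F$, and $sz\in B$. Thus all levels
$gC_j$ with $g\in\partial_KT_j$ lie in $KB$, which has measure at most
$\varepsilon$.
\end{proof}

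\begin{corollary}\label{cor:dense}
For a free process $\nu$, the measures $\gamma(c,\nu)$ with $c$ continuous
are dense in $E(\nu)$.
\end{corollary}
\begin{proof}
Fix $\lambda\in E(\nu)$, a finite set $K$, an integer $k$ and
$\varepsilon>0$. Take the castle of Lemma~\ref{lem:castle}, and subdivide
its bases so that $y^k_{T_j}$ is constant on $C_j$. Since $\nu$ has no
atoms, there is a Borel partition of $C_j$ into sets $C_{j,a}$, indexed by
$a\in(\{0,1\}^k)^{T_j}$, with
\[
 \nu(C_{j,a})=\lambda\bigl(y\in C_j,\ x^k_{T_j}=a\bigr).
\]
On $gC_{j,a}$, $g\in T_j$, let $c$ be the word $a_g$ followed by zeros.
Put $c=0$ outside the castle. If $Kg\subseteq T_j$, invariance shows that
$\lambda$ and $\gamma(c,\nu)$, restricted to $\{y\in gC_j\}$, give the
same distribution to $(x^k_K,y^k_K)$. The other levels have total measure
at most $\varepsilon$. Finally, approximate the finitely many level sets
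of $c$ by a clopen partition.
\end{proof}

Fix finite sets $K_1\subseteq K_2\subseteq\cdots$ with union $\Gamma$.

\begin{lemma}[A clock with variable scale]\label{lem:clock}
There is a Borel function $(s,y)\mapsto u_s(y)$ from
$[1,\infty)\times\Omega$ to $(0,1)$ with the following properties, for
every free process $\nu$ and every $s\geq1$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
\item The law of $u_s$ under $\nu$ has no atoms.
\item The function is jointly continuous at $(s,y)$ for $\nu$-almost every
$y$.
\item If $n\leq s$, then outside a set of measure at most $2^{1-n}$ one
has $u_s(gy)=u_s(y)$ for all $g\in K_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:castle} to $(K_n,2^{-n})$. Let $m_n(y)$ be the index
of the tower containing $y$, and put $m_n(y)=\infty$ outside the castle.
The towers are clopen, so $m_n$ is a continuous map to the one-point
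compactification $\overline\N$. Choose a topological embedding $\iota$ of
the compact zero-dimensional space $\overline\N^{\N}$ in $(0,1)$, and set
\[
 u_n=\iota(m_n,m_{n+1},\ldots).
\]
For each $r\geq n$, a fiber of $u_n$ lies in a fiber of $m_r$, which has
measure at most $2^{-r}$. Thus $u_n$ has no atoms. Summing the boundary
estimates over $r\geq n$ proves (iii) for $s=n$.

For $n\leq s<n+1$ define
\[
 u_s(y)=
 \begin{cases}
  u_{n+1}(y),&u_{n+1}(y)<s-n,\\
  u_n(y),&u_{n+1}(y)\geq s-n.
 \end{cases}
\]
This function has no atoms, since $u_n$ and $u_{n+1}$ have none. The image
of $\iota$ is compact in $(0,1)$, so $u_s=u_n$ for all $s$ close to an
integer $n$. At other values of $s$, discontinuity is possible only on the
null set $\{u_{n+1}=s-n\}$. Finally $u_s$ is a function of $u_r$ for every
integer $r\leq s$. This gives (iii) in general.
\end{proof}

\section{Time sharing between codes}\label{sec:sharing}

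For a family $(\nu_t)_{t\in P}$ put
$\E=\{(t,\lambda):\lambda\in E(\nu_t)\}$, with the topology induced from
$P\times M(\Omega\times\Omega)$. The fiber of a subset $\U\subseteq\E$
over $t$ is written $\U_t$.

\begin{proposition}[Codes in a convex open set]\label{prop:sharing}
Let $(\nu_t)$ be a weakly continuous family of free ergodic processes. Let
$\U\subseteq\E$ be relatively open with nonempty convex fibers. There are
codes $c_t$ such that $\gamma(c_t,\nu_t)\in\U_t$ for all $t$ and the
function $(t,\lambda)\mapsto\Delta(c_t,\lambda)$ is continuous on $\E$.
\end{proposition}
\begin{proof}
By Corollary~\ref{cor:dense}, each fiber $\U_t$ contains the graph of a
continuous code. The same code works at all nearby parameters. Choose a
locally finite partition of unity $(p_i)_{i\in I}$ on $P$ and continuous
codes $c_i$ with $\gamma(c_i,\nu_t)\in\U_t$ for $t\in\supp p_i$. Order $I$
linearly. For each $t$, the intervals
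\[
 L_i(t)=\Bigl[\,\sum_{j<i}p_j(t),\ \sum_{j\leq i}p_j(t)\Bigr)
\]
partition $[0,1)$. Define $c_{t,s}(y)=c_i(y)$ when $u_s(y)\in L_i(t)$.

\smallskip\noindent\emph{A locally uniform scale.}
We claim that every $t_0$ has a neighborhood $V$ and an integer $n$ with
\begin{equation}\label{eq:scale}
 \gamma(c_{t,s},\nu_t)\in\U_t\qquad(t\in V,\ s\geq n).
\end{equation}
The set $I_0=\{i:t_0\in\supp p_i\}$ is finite, and all other $p_i$ vanish
on one neighborhood of $t_0$. The convex hull $Q$ of the measures
$\gamma_i=\gamma(c_i,\nu_{t_0})$, $i\in I_0$, is a compact subset of
$\U_{t_0}$. By compactness there are a neighborhood $V$ of $t_0$, a finite
set $K$, an integer $k$ and $\eta>0$ with the following property. If
$t\in V$, and $\lambda\in E(\nu_t)$ agrees to within $\eta$ with one
member of $Q$ on every cylinder $w$ in the variables $(x^k_K,y^k_K)$, then
$\lambda\in\U_t$.

Let $f_{i,w}(y)$ be the indicator of $(\hat c_i(y),y)\in w$. This function
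is continuous. For a finite set $F$ write
$A_Ff(y)=|F|^{-1}\sum_{g\in F}f(gy)$. The mean ergodic theorem gives $F$
such that
\begin{equation}\label{eq:ergodic}
 \sum_{i\in I_0}\|A_Ff_{i,w}-\gamma_i(w)\|_{L^1(\nu_t)}<\eta/2
 \qquad\text{for all }w
\end{equation}
at $t=t_0$. Shrink $V$ so that this holds throughout $V$ and only the
indices in $I_0$ occur there. Choose $n$ with $K\cup F\subseteq K_n$ and
$2^{2-n}<\eta/2$.

Fix $t\in V$ and $s\geq n$, and put $S_i=\{u_s\in L_i(t)\}$. Outside a set
of measure at most $2^{1-n}$, the point $y$ and all its translates by
$K\cup F$ lie in the same $S_i$. Hence $\gamma(c_{t,s},\nu_t)(w)$ is
within $2^{1-n}$ of
\[
 \int\sum_i1_{S_i}f_{i,w}\,d\nu_t
 =\frac1{|F|}\sum_{g\in F}\int\sum_i1_{S_i}(gy)f_{i,w}(gy)\,d\nu_t(y).
\]
For the same reason, this is within $2^{1-n}$ of
$\sum_i\int_{S_i}A_Ff_{i,w}\,d\nu_t$. By \eqref{eq:ergodic}, the last sum
is within $\eta/2$ of $\sum_i\nu_t(S_i)\gamma_i(w)$. The measure
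$\sum_i\nu_t(S_i)\gamma_i$ belongs to $Q$. This proves \eqref{eq:scale}.

\smallskip\noindent\emph{A continuous choice of scale.}
Take a second locally finite partition of unity $(q_\alpha)$, subordinate
to these neighborhoods, and let $n_\alpha$ be the corresponding integers.
The continuous function $s(t)=\sum_\alpha q_\alpha(t)n_\alpha$ is at least
$n_\alpha$ for some $\alpha$ with $q_\alpha(t)>0$. Thus the codes
$c_t=c_{t,s(t)}$ have their graphs in $\U$.

Fix $t_0$. By Lemma~\ref{lem:clock}, for $\nu_{t_0}$-almost every $y_0$
the clock is continuous at $(s(t_0),y_0)$ and its value there is interior
to one interval $L_i(t_0)$. The endpoints of the intervals are continuous
in $t$, so $c_t(y)=c_i(y)$ near $(t_0,y_0)$. Now let
$(t_n,\lambda_n)\to(t_0,\lambda)$ in $\E$. The measures
$\delta_{t_n}\times\lambda_n$ converge weakly to
$\delta_{t_0}\times\lambda$. The bounded function
$(t,x,y)\mapsto\rho(x_e,c_t(y))$ is continuous almost everywhere for the
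limit measure. Therefore
$\Delta(c_{t_n},\lambda_n)\to\Delta(c_{t_0},\lambda)$.
\end{proof}

\section{Joinings with large mutual information}\label{sec:entropy}

For $\lambda\in E(\nu)$ with first marginal $\mu'$, define
\begin{equation}\label{eq:information}
 I_k(\lambda)=\sup_l\bigl(h_l(\nu)-h_\lambda(y^l\mid x^k)\bigr)
 =\sup_l\bigl(h_k(\mu')-h_\lambda(x^k\mid y^l)\bigr).
\end{equation}
The second expression shows that the terms increase with $l$ and that
$I_k(\lambda)\leq h_k(\mu')$. By \ref{ext:entropy}, $I_k$ is affine. For a
regular family $(\nu_t)$, the first expression shows that $I_k$ is lower
semicontinuous on $\E$.

The next lemma is an instance of Shannon's random coding method. The
joining in it need not be ergodic.

\begin{lemma}[Random block codes]\label{lem:block}
Let $\lambda\in J(\mu,\nu)$, let $S\subset\Gamma$ be finite, and fix
$k,l$. Choose a random map $f:(\{0,1\}^l)^S\to(\{0,1\}^k)^S$ with
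independent values, where $f(b)$ has the conditional law of $x^k_S$ given
$y^l_S=b$. Let $Y$ be independent of $f$ and have the law of $y^l_S$. Then
$(f(Y),Y)$ has the law of $(x^k_S,y^l_S)$ under $\lambda$. For $j\leq k$,
the truncation $f^j$ satisfies
\[
 H\bigl(f^j(Y)\mid f\bigr)\geq
 \int\min\bigl(-\log\nu[y^l_S],\,-\log\mu[x^j_S]\bigr)\,d\lambda-\log2 .
\]
\end{lemma}
\begin{proof}
Patterns $b$ of probability zero may be assigned any value. The first
assertion follows from the definition. The entropy on the left is the
expectation of $-\log W$, where
\[
 W=\sum_{b'}\nu[b']\,1\{f^j(b')=f^j(Y)\}.
\]
Condition on $Y=b$ and $f^j(b)=a$. The other values of $f$ keep their
distributions, so the conditional expectation of $W$ is
\[
 \nu[b]+\sum_{b'\ne b}\lambda(x^j_S=a,\ y^l_S=b')\leq\nu[b]+\mu[a].
\]
Apply Jensen's inequality and average over $(a,b)$.
\end{proof}

\begin{proposition}\label{prop:information}
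Let $\mu,\nu$ be ergodic processes with $h(\mu)\leq h(\nu)$. Let
$\lambda\in J(\mu,\nu)$, $k\in\N$ and $\delta>0$. Every neighborhood of
$\lambda$ in $E(\nu)$ contains a measure $\lambda'$ with
\[
 I_j(\lambda')>h_j(\mu)-\delta\qquad\text{for all }j\leq k .
\]
\end{proposition}
\begin{proof}
After increasing $k$, it suffices to match the law of $(x^k_K,y^k_K)$ to
within $\eta$, for a given finite set $K$ and $\eta>0$. Choose $l\geq k$
with $h_l(\nu)>h_k(\mu)-\delta/2$. In the notation of
Lemma~\ref{lem:block},
\[
 H\bigl(Y\mid f^j(Y),f\bigr)=H(Y)-H\bigl(f^j(Y)\mid f\bigr).
\]
The lemma and \ref{ext:SMB}, applied to the two marginals, give
\begin{equation}\label{eq:block}
 H\bigl(Y\mid f^j(Y),f\bigr)\leq
 |S|\bigl(h_l(\nu)-h_j(\mu)+3\delta/4\bigr)\qquad(j\leq k)
\end{equation}
for all sufficiently invariant $S$.

By \ref{ext:tiling}, choose a zero-entropy tiling whose finitely many
shapes are $(K,\eta)$-invariant and satisfy \eqref{eq:block}. Encode a
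tiling by writing the symbol $S$ at $g$ when $Sg$ is a tile, and a blank
at every other site. Let $\tau$ be a random element of the orbit closure
with an invariant law. If $p_S$ is the probability that $\tau_e=S$, then
$\sum_Sp_S|S|=1$.

Choose $\tau$, a point $y$ with law $\nu$, and one random map $f_S$ for
each shape, all independently. On each tile $Sg$ define $x$ by
\[
 (gx)^k_S=f_S\bigl((gy)^l_S\bigr),
\]
with all later digits zero. The law $\lambda'$ of $(x,y)$ is invariant and
belongs to $E(\nu)$. The probability that $K$ is not contained in the tile
through $e$ is $\sum_Sp_S|\partial_KS|<\eta$. Conditionally on a tiling
for which it is contained in that tile, $(x^k_K,y^k_K)$ has the same law
as under $\lambda$. Thus $\lambda'$ lies in the given neighborhood.

Write $\mathbf f=(f_S)_S$. The expected number of tiles of shape $S$
meeting a finite set $F$ is $p_S|S^{-1}F|$. Conditioning on $\tau$ and
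adding \eqref{eq:block} over these tiles gives
\[
 H\bigl(y^l_F\mid x^j,\tau,\mathbf f\bigr)\leq
 \sum_Sp_S\,|S^{-1}F|\,|S|\,\bigl(h_l(\nu)-h_j(\mu)+3\delta/4\bigr).
\]
Along a F\o lner sequence $|S^{-1}F|/|F|\to1$. The process $\tau$ has
entropy zero. So does $\mathbf f$, regarded as a finite-valued process
which is constant on $\Gamma$. Hence
\[
 h_{\lambda'}(y^l\mid x^j)\leq h(\tau,\mathbf f)+h(y^l\mid x^j,\tau,\mathbf f)
 \leq h_l(\nu)-h_j(\mu)+3\delta/4 .
\]
The conclusion follows from \eqref{eq:information}.
\end{proof}

\section{Approximation of sections by graphs}\label{sec:proof}

In this section we assume (S) of Theorem~\ref{thm:main}. Under (O), this
hypothesis holds in both directions.

\subsection{Controlling the law of the output}

\begin{lemma}\label{lem:test}
For $t_0\in P$ and $\varepsilon>0$, there are an open neighborhood $V$ of
$t_0$ and a relatively open set $\T\subseteq\E$ with convex fibers such
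that
\begin{equation}\label{eq:test}
 t\in V,\quad\gamma(c,\nu_t)\in\T_t
 \quad\Longrightarrow\quad\dbar(\mu_t,\hat c_*\nu_t)<\varepsilon .
\end{equation}
These pairs can be chosen with the following further property. If
$(V^1,\T^1),\ldots,(V^r,\T^r)$ are finitely many of them and
$t\in\bigcap_iV^i$, then $J_t$ lies in the closure of $\bigcap_i\T^i_t$.
\end{lemma}
\begin{proof}
Apply \ref{ext:FD} to $\mu_{t_0}$ and $\varepsilon/2$, obtaining $k$,
$\delta$ and $N$. Put
\begin{align*}
 V&=\{t:\mu_t\in N,\ h_k(\mu_t)>h_k(\mu_{t_0})-\delta\},\\
 \T&=\{(t,\lambda)\in\E:\text{the first marginal of $\lambda$ is in }N,\
 I_k(\lambda)>h_k(\mu_t)-\delta\}.
\end{align*}
Both sets are open, by regularity and the lower semicontinuity of $I_k$.
The fibers of $\T$ are convex because $I_k$ is affine. Under the
hypothesis of \eqref{eq:test}, the process $\mu'=\hat c_*\nu_t$ is
ergodic, lies in $N$, and satisfies $h_k(\mu')>h_k(\mu_{t_0})-2\delta$.
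The same is true of $\mu_t$. Both are therefore within $\varepsilon/2$ of
$\mu_{t_0}$. For the last assertion, apply
Proposition~\ref{prop:information} at $t$ with the largest $k$ and the
smallest $\delta$ that occur.
\end{proof}

\begin{corollary}\label{cor:lsc}
The family $t\mapsto J_t$ is lower semicontinuous. Every section of $J$
over a closed subset of $P$ extends over $P$.
\end{corollary}
\begin{proof}
Let $\lambda\in J_{t_0}$ and $\varepsilon>0$, and take $(V,\T)$ from
Lemma~\ref{lem:test}. By that lemma and Corollary~\ref{cor:dense}, there
is a continuous code $c$ such that $\gamma(c,\nu_t)\in\T_t$ and
$d(\gamma(c,\nu_t),\lambda)<\varepsilon$ at $t=t_0$. These conditions
persist for nearby $t$. For such $t$, equations \eqref{eq:test} and
\eqref{eq:lift} give $\lambda'\in J_t$ with
$\Delta(c,\lambda')<\varepsilon$. Then $d(\lambda',\lambda)<2\varepsilon$
by \eqref{eq:metric}. The second assertion is \ref{ext:Michael}.
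\end{proof}

\subsection{One approximation step}

For $\lambda\in M(\Omega\times\Omega)$ put
$\theta(\lambda)=\inf_c\Delta(c,\lambda)$. Every code can be approximated
in measure by continuous codes, so the infimum may be restricted to
continuous $c$. Thus $\theta$ is upper semicontinuous. It vanishes exactly
when $x_e$ is a measurable function of $y$. By invariance, this means that
$\lambda$ is the graph of a factor map.

\begin{proposition}\label{prop:step}
Let $\lambda$ be a section of $J$, and let $\varepsilon:P\to(0,\infty)$ be
continuous. There is a section $\lambda'$ of $J$ with
\[
 d(\lambda'_t,\lambda_t)<2\varepsilon(t),\qquad
 \theta(\lambda'_t)<\varepsilon(t)\qquad(t\in P).
\]
\end{proposition}
\begin{proof}
For each $t_0$, apply Lemma~\ref{lem:test} with accuracy
$\varepsilon(t_0)/2$. Shrink $V$ so that
$\varepsilon(t)>\varepsilon(t_0)/2$ on it. Choose a locally finite closed
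cover $(P_\alpha)$ refining these neighborhoods, and let $\T^\alpha$ be
the open set belonging to a neighborhood which contains $P_\alpha$. Define
\[
 \U=\bigl\{(t,\kappa)\in\E:\ d(\kappa,\lambda_t)<\varepsilon(t),
 \text{ and }\kappa\in\T^\alpha_t\text{ whenever }t\in P_\alpha\bigr\}.
\]
For each $\alpha$ the last condition is open, because $P_\alpha$ is
closed. Local finiteness makes $\U$ open. Its fibers are convex, and they
are nonempty by Lemma~\ref{lem:test}. Let $c_t$ be the codes given by
Proposition~\ref{prop:sharing}. By \eqref{eq:test} and \eqref{eq:lift},
the convex sets
\[
 W_t=\{\kappa\in J_t:\Delta(c_t,\kappa)<\varepsilon(t)\}
\]
are nonempty.

By Corollary~\ref{cor:lsc}, a section of $J$ passes through any given
point of $W_{t_0}$. It remains in $W_t$ for $t$ near $t_0$, by the
continuity assertion of Proposition~\ref{prop:sharing}. A partition of
unity combines these local sections into a section $\lambda'$ of $W$. Then
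$\theta(\lambda'_t)<\varepsilon(t)$. By \eqref{eq:metric}, both
$\lambda'_t$ and $\lambda_t$ are at distance less than $\varepsilon(t)$
from $\gamma(c_t,\nu_t)$.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $P_0=\varnothing$. In case (S), put $O_n=\{\theta<1/n\}$. In
case (O), let $O_1,O_2,\ldots$ list these sets together with their images
under the exchange of $x$ and $y$. In both cases the $O_n$ are open and
$G_t=J_t\cap\bigcap_nO_n$.

Start with $\lambda^0=\lambda$ and $r_0=\min(\varepsilon/2,1)$. Suppose
that a section $\lambda^{n-1}$ of $J$ and a positive continuous function
$r_{n-1}$ have been constructed. Proposition~\ref{prop:step}, with the two
families exchanged if necessary, gives a section $\lambda^n$ of $J$ with
values in $O_n$ and
$d(\lambda^n_t,\lambda^{n-1}_t)<r_{n-1}(t)/2$. Put
\[
 r_n(t)=\tfrac12\min\bigl(r_{n-1}(t),\
 \dist(\lambda^n_t,\,M(\Omega\times\Omega)\setminus O_n)\bigr).
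\]
This function is positive and continuous. For each $t$, the closed balls
of radius $r_n(t)$ about $\lambda^n_t$ are nested, and for $n\geq1$ the
$n$th ball lies in $O_n$. Since $r_n\leq2^{-n}$, the sections converge
uniformly. Their limit is a section of $G$ within $r_0$ of $\lambda$.

For nonempty $P_0$, apply this result over $P\setminus P_0$ with tolerance
$\min(\varepsilon(t),\dist(t,P_0))$. The resulting section extends
continuously by $\lambda$ on $P_0$. This proves (i). For (ii), extend the
given section to a section of $J$ by Corollary~\ref{cor:lsc}, and apply
(i).
\end{proof}

\section{Classification and the centralizer}\label{sec:classification}

\subsection{The entropy function}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
Take two Bernoulli fields with the same entropy function and an
isomorphism over a closed set $P_0$. Choose a locally finite closed cover
$(Q_\alpha)$ such that both fields are isomorphic to regular families over
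each $Q_\alpha$. Well-order the indices. Suppose that the isomorphism has
been extended over $P_0\cup\bigcup_{\beta<\alpha}Q_\beta$. This set is
closed. Theorem~\ref{thm:main}(ii), transported by
Lemma~\ref{lem:continuity}, extends the isomorphism from its intersection
with $Q_\alpha$ to all of $Q_\alpha$. At every stage, continuity on the
union follows from local finiteness. Transfinite induction gives an
extension over $P$. Applying the same statement to $P\times[0,1]$ and its
closed subset $(P\times\{0,1\})\cup(P_0\times[0,1])$ proves uniqueness up
to homotopy.

The entropy of a Bernoulli field is positive. It is locally a supremum of
continuous functions, and so is lower semicontinuous. Conversely, a lower
semicontinuous function $h:P\to(0,\infty]$ is the limit of an increasing
sequence of nonnegative continuous functions $a_k$. Put $b_0=0$ and
$b_k=\min(a_k,b_{k-1}+\log2)$. Then $b_k$ increases to $h$, because at
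each point either $b_k=a_k$ infinitely often or $b_k\to\infty$. Let
$\mu_t$ make all digits at all sites independent, where the $k$th digit
equals $1$ with the probability in $[0,1/2]$ whose binary entropy is
$b_k(t)-b_{k-1}(t)$. This is a regular family of Bernoulli processes with
$h_k(\mu_t)=b_k(t)$.
\end{proof}

In particular there is a regular family $(\beta_r)_{r\in(0,\infty]}$ of
independent processes with $h(\beta_r)=r$. Every Bernoulli field with
continuous entropy function $h$ is isomorphic to $(\beta_{h(t)})$.

\subsection{Symmetries of one Bernoulli shift}

\begin{proof}[Proof of Theorem~\ref{thm:centralizer}]
Apply Theorem~\ref{thm:main} to the constant families $\mu_t=\nu_t=\mu$.
Part (ii) says that every continuous map into $C(\mu)$ from a closed
subset of a metrizable space extends. Thus $C(\mu)$ is an absolute retract
and is contractible. In part (i), take $P=J(\mu,\mu)\times(0,1]$, the
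section $(\lambda,s)\mapsto\lambda$, and the tolerance $s$. The resulting
section extends by the identity at $s=0$ and is the required homotopy.

In particular $C(\mu)$ is dense in $J(\mu,\mu)$. Graph joinings are
ergodic, hence extreme, and $\mu\times\mu$ is not a graph. Mixing with
$\mu\times\mu$ therefore shows that the complement of $C(\mu)$ is also
dense. A dense locally compact subspace of a Hausdorff space is open, so
$C(\mu)$ is not locally compact. By Dobrowolski and Toru\'nczyk \cite{DT},
a Polish group which is an absolute neighborhood retract and is not
locally compact is an $\ell^2$-manifold. A contractible $\ell^2$-manifold
is homeomorphic to $\ell^2$ \cite{Henderson}.
\end{proof}

\begin{corollary}\label{cor:circle}
For $\Gamma=\Z$, the quotient of $C(\mu)$ by its center is an
$\ell^2$-manifold with the homotopy type of $S^1$.
\end{corollary}
\begin{proof}
The center consists of the powers of the shift \cite{Rudolph}. By mixing,
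their graphs accumulate only at $\mu\times\mu$. They therefore form a
closed discrete subgroup isomorphic to $\Z$. The quotient map is a
covering with contractible total space.
\end{proof}

\begin{corollary}[A continuous cross section]\label{cor:section}
For a Bernoulli process $\mu$, the quotient map
$\Aut(\Omega,\mu)\to\Aut(\Omega,\mu)/C(\mu)$ has a continuous section.
\end{corollary}
\begin{proof}
Choose a homeomorphism $\xi:\Omega\to A$. For $S\in\Aut(\Omega,\mu)$, the
code $\xi S$ defines an isomorphism from $\mu$ onto a process $\mu_S$. Two
transformations give the same process exactly when they lie in the same
left coset of $C(\mu)$. The map $S\mapsto\mu_S$ is $\dbar$-continuous, so
these processes form a regular family over the metrizable coset space. By
Theorem~\ref{thm:main}, this family is isomorphic to the constant family
$\mu$. Each isomorphism from $\mu$ to $\mu_S$ is given by a code $\xi S'$
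with $S'\in S\,C(\mu)$. By Lemma~\ref{lem:continuity}, $S'$ depends
continuously on the coset.
\end{proof}

\subsection{A common source for all B-processes}

\begin{corollary}\label{cor:source}
Let $\mathcal B$ be the space of B-processes with the metric $\dbar$. There
are codes $c_\mu$, depending continuously in $\beta_\infty$-measure on
$\mu\in\mathcal B$, such that $\hat c_\mu$ carries $\beta_\infty$ to
$\mu$. The space $\mathcal B$ is an absolute retract. The same holds for
the B-processes over a fixed finite alphabet.
\end{corollary}
\begin{proof}
Apply case (S) of Theorem~\ref{thm:main} to the identity family over
$\mathcal B$ and the constant source $\beta_\infty$. The map
$c\mapsto\hat c_*\beta_\infty$ is continuous from the space of codes to
$\mathcal B$, and we have found a continuous section of it. For an
alphabet with at least two points, the space of codes under convergence in
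measure is homeomorphic to $\ell^2$ \cite{BP}. Hence $\mathcal B$ is
homeomorphic to a retract of $\ell^2$.
\end{proof}

\section{Anosov diffeomorphisms and two examples}\label{sec:examples}

In this section $\Gamma=\Z$. Let $X$ be a closed connected Riemannian
manifold with normalized volume $m$. Let $\mathcal A$ be the set of $C^2$
Anosov diffeomorphisms preserving $m$, with the $C^1$ topology. Write
$h(f)$ for the entropy of $(X,m,f)$.

\begin{corollary}\label{cor:anosov}
There are isomorphisms $\Phi_f$ from $(X,m,f)$ to $\beta_{h(f)}$ which
depend continuously in measure on $f\in\mathcal A$. For $h(f)=h(g)$, the
conjugacies $\Psi_{g,f}=\Phi_g^{-1}\Phi_f\in\Aut(X,m)$ are continuous in
$(g,f)$ and satisfy $\Psi_{f,f}=\id$ and
$\Psi_{g',g}\Psi_{g,f}=\Psi_{g',f}$.
\end{corollary}
\begin{proof}
Let $\zeta_f\in M(X^\Z)$ be the law of the orbit $(f^nz)_n$, where $z$ has
law $m$. We show that $(\zeta_f)$ is a Bernoulli field with continuous
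entropy.

Fix $f_0\in\mathcal A$. It is topologically mixing and has a Markov coding
$\pi:\Sigma\to X$ by a mixing subshift of finite type. For $f$ near $f_0$,
structural stability gives a H\"older conjugacy $\chi_f$ from $f_0$ to
$f$. Both $\chi_f$ and the unstable bundle $E^u_f$ depend continuously on
$f$ in the uniform topology \cite[Chapters~18--19]{KH}. Put
$\pi_f=\chi_f\pi$. The potentials
\[
 \phi_f=-\log\bigl|\det Df|_{E^u_f}\bigr|\circ\pi_f
\]
are H\"older on $\Sigma$ and are continuous in $f$ for the supremum norm.
By \cite[Chapters~1 and~4]{Bowen}, $\phi_f$ has pressure zero and a unique
equilibrium state $\mu_f$. This measure is Bernoulli, and $\pi_f$ is an
isomorphism from $\mu_f$ to $(X,m,f)$.

Entropy is upper semicontinuous on $M(\Sigma)$. Hence, if $f_n\to f$,
every limit of the measures $\mu_{f_n}$ is an equilibrium state for
$\phi_f$. Uniqueness makes $f\mapsto\mu_f$ continuous. Its entropy
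$-\int\phi_f\,d\mu_f$ is continuous as well, so the family is regular. The
map which sends $z\in\Sigma$ to the $f$-orbit of $\pi_f(z)$ is jointly
continuous in $(f,z)$. It is therefore an isomorphism of fields near
$f_0$.

Theorem~\ref{thm:classification} now identifies $(\zeta_f)$ with
$(\beta_{h(f)})$. The remaining assertions follow from
Lemma~\ref{lem:continuity}, after projecting $X^\Z$ to its zeroth
coordinate.
\end{proof}

The following examples show the role of the two hypotheses in
Definition~\ref{def:field}.

\begin{example}[A nontrivial field with isomorphic fibers]\label{ex:hopf}
Let $\Z$ act on $S^3\subset\mathbb C^2$ by multiplication by
$e^{2\pi i\alpha}$, with $\alpha$ irrational. For $t\in S^2$ let $\zeta_t$
be the Haar measure on the Hopf circle over $t$. This field is locally
isomorphic to the constant field given by the rotation of $S^1$. Every
isomorphism from that rotation to $\zeta_t$ has the form $z\mapsto zv_t$,
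for a unique point $v_t$ over $t$. A continuous family of isomorphisms
would give a continuous section $t\mapsto v_t$ of the Hopf fibration. Thus
the field is not constant.
\end{example}

\begin{example}[Weak continuity is not sufficient]\label{ex:weak}
Let $\kappa$ be the fair coin process. Choose periodic measures $a_n,b_n$
on $\{0,1\}^\Z$ which both converge weakly to $\kappa$, with least periods
that are distinct primes for each $n$. The only joining of $a_n$ and $b_n$
is their product.

Write $a_n$ as a labeling of the rotation on $\Z/p$. Replace this rotation
by the Markov chain which stays in place with probability $r\in(0,1/2]$
and advances otherwise. The chain is mixing. Its labeled process is thus a
nontrivial factor of a Bernoulli shift and is Bernoulli \cite{OrnBook}. As
$r\to0$ this process converges weakly to $a_n$. By the observation at the
end of Section~\ref{sec:theorems}, its entropy is continuous in $r$ and
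tends to zero. Perturb $b_n$ in the same way. The intermediate value
theorem gives Bernoulli processes $\mu_n,\nu_n$ of equal entropy,
arbitrarily close to $a_n,b_n$. By compactness, we may choose them so that
all of $J(\mu_n,\nu_n)$ is within $1/n$ of $a_n\times b_n$.

Put $\mu_\infty=\nu_\infty=\kappa$. We obtain two weakly continuous
families of Bernoulli processes over $\overline\N$ with the same entropy
function. Every continuous family of joinings takes the value
$\kappa\times\kappa$ at $\infty$. Hence there is no continuous family of
factor maps in either direction.
\end{example}

\paragraph{Remaining questions.}
Lemma~\ref{lem:castle} uses the zero-dimensionality of $\Omega$. Suppose
that a field on an arbitrary compact $\Gamma$-space has Bernoulli fibers
and is the image of a constant Bernoulli field under a continuous family
of factor maps. We do not know whether it must be a Bernoulli field. The
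analogues of Theorem~\ref{thm:main} for Bernoulli flows and for Krieger's
generator theorem are further problems. For nonamenable groups, the
arguments of Sections~\ref{sec:castle} and~\ref{sec:entropy} are
unavailable, and we do not know whether the centralizer of a Bernoulli
shift with finite base is connected.

\end{document}
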